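\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Li}{\operatorname{Li}_2}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}

\begin{document}
\title{Large deviations of heat transfer in the Kipnis--Marchioro--Presutti chain}
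\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
One unit of energy is released at the origin of the Kipnis--Marchioro--Presutti chain. We prove that the fraction found to the right of the origin at time $t$ satisfies a large deviation principle with speed $\sqrt t$. The rate function is, over its whole range, the one predicted by Bettelheim, Smith and Meerson. The result extends to general redistribution laws and to random walks in space-time i.i.d.\ environments. The proof compares these models with the exactly solvable Beta random walk, and rests on an exact identity that bounds the gradient of its value function.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

The Kipnis--Marchioro--Presutti (KMP) chain \cite{KMP} is a basic model of heat conduction, in which neighbouring sites repeatedly pool their energies and share the sum at random. If all the energy starts at the origin, about half of it lies on each side at a late time. Bettelheim, Smith and Meerson \cite{BSM1,BSM2} computed the probability of any other proportion by solving the equations of macroscopic fluctuation theory \cite{MFT} with the inverse scattering method. Their derivation assumes that this theory applies to the chain. The standard justification \cite{KOV} is not available, because the mobility is quadratic and the energies have only exponential tails \cite{BGL}. In this paper we prove their formula.

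We start from the idea of Barraquand and Corwin \cite{BC}: when the transition probabilities of a random walk in random environment (RWRE) are Beta distributed, the Laplace transform of its quenched distribution is a Fredholm determinant. The KMP energies are also the quenched distribution of an RWRE \cite{BCa}, for which no such formula is known. We show that the two models have the same large deviations.

The obstacle is that, at speed $\sqrt t$, a positive fraction of the energy can condense in a microscopic region at finite cost. We overcome it with a second exact property of the Beta walk. Under any exponential tilt, the mean gradient of the backward solution remains bounded. The Beta walk therefore supplies Lipschitz test functions, and with them the two models can be compared over short time steps.

\section{Definitions and main results}

\subsection{The models}
Throughout, $B$ is a non-constant random variable in $(0,1)$ such that
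\begin{equation}\label{eq:hyp}
\E[B]=\tfrac12,\qquad \E\big[B^{-c_0}+(1-B)^{-c_0}\big]<\infty\quad\text{for some }c_0>0 .
\end{equation}
We define $\alpha>0$ by
\[
\sigma^2:=\operatorname{Var}(B)=\frac1{4(2\alpha+1)},\qquad\text{so that}\qquad \tfrac14-\sigma^2=2\alpha\sigma^2 .
\]
If $B$ has the $Beta(\alpha,\alpha)$ law, this $\alpha$ is its parameter.

\begin{definition}\label{def:kmp}
In the \emph{KMP chain}, the site $x\in\Z$ carries an energy $p_x\geqslant0$. Each edge $(x,x+1)$ rings at rate $1$. An independent copy of $B$ is then drawn, and $(p_x,p_{x+1})$ is replaced by $(1-B,B)\cdot(p_x+p_{x+1})$.
\end{definition}

The original model has $B$ uniform, so that $\alpha=1$. Call the clocks and the variables $B$ the environment. Consider a walker $X_t$ who, whenever an adjacent edge rings, goes to its right end with probability $B$ and to its left end otherwise. If the total energy is $1$, then $p(t)$ is the law of $X_t$ given the environment \cite{BCa}.

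\begin{definition}\label{def:walk}
In the \emph{discrete RWRE}, $(B_{t,x})$ are independent copies of $B$. A walker at $x$ at time $t\in\Z_{\geqslant0}$ moves to $x+1$ with probability $B_{t,x}$, and to $x-1$ otherwise. It starts on even sites. When $B$ has the $Beta(\frac12,\frac12)$ law, we call it the \emph{arcsine walk}.
\end{definition}

A \emph{model} is either of these two processes. We write $\mathsf P,\mathsf E$ for the law of the walker given the environment, and $\PP,\E$ for the law of the environment.

\subsection{Large deviations of the heat transfer}
Let $X_0=0$ and $J_t=\mathsf P(X_t>0)$. In the KMP chain, $J_t=\sum_{x\geqslant1}p_x(t)$. With $\Li$ the dilogarithm, set
\begin{equation}\label{eq:Lambda}
\Lambda(\lambda)=\frac\lambda2-\frac1{8\pi}\int_\R\Li\big(-\lambda^2w^2e^{-w^2}\big)\frac{\mathrm dw}{w^2}.
\end{equation}

\begin{theorem}\label{thm:main}
For every model satisfying \eqref{eq:hyp} and every $\lambda\in\R$,
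\[
\lim_{t\to\infty}\frac1{\alpha\sqrt t}\log\E\Big[e^{\lambda\alpha\sqrt t\,J_t}\Big]=\Lambda(\lambda).
\]
\end{theorem}

The function $\Lambda$ is differentiable on $\R$, with
\[
\Lambda'(\lambda)=\frac12+\frac1{4\pi\lambda}\int_\R\log\big(1+\lambda^2w^2e^{-w^2}\big)\frac{\mathrm dw}{w^2}.
\]
The substitution $w\to w/\lambda$ shows that $\Lambda'$ tends to $1$ at $+\infty$ and to $0$ at $-\infty$. The G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DZ} then gives the following.

\begin{corollary}\label{cor:ldp}
The variables $J_t$ satisfy a large deviation principle with speed $\alpha\sqrt t$ and rate function $I(j)=\sup_\lambda\{\lambda j-\Lambda(\lambda)\}$. Every $j\in(0,1)$ is of the form $\Lambda'(\lambda)$, and then $I(j)=\lambda\Lambda'(\lambda)-\Lambda(\lambda)$.
\end{corollary}

\begin{remark}
To recover the normalization of \cite{BSM1}, take $\alpha=1$ and $t=2T$. Then
\[
\frac1{\sqrt T}\log\E\Big[e^{\lambda\sqrt T(J_{2T}-1/2)}\Big]\longrightarrow-\frac1{8\pi}\int_\R\Li\big(-\lambda^2k^2e^{-2k^2}\big)\frac{\mathrm dk}{k^2}.
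\]
We are not aware of an earlier proof of this formula for the KMP chain.
\end{remark}

\begin{remark}
Krajenbrink and Le Doussal \cite{KL} obtained the same formula, at a physical level of rigour, for diffusion in a random velocity field. The Beta walk is studied from this point of view in \cite{HKL}. These papers also move the observation point to a distance of order $\sqrt t$ and predict a phase transition there, which we do not treat. The predictions of \cite{DG} concern a different initial condition, a step in temperature. On the rigorous side, \cite{GS} proves large deviation principles for related models in a limit of large spin, and \cite{Hey} shows that the KMP process has pathological large deviations in dimension $d\geqslant2$.
\end{remark}

\subsection{Universality}
For a large parameter $M$, put $N=M/\alpha$. Let $\rho_s$ be the quenched law of $X_{sN^2}/N$, with integer parts in discrete time. We write $\langle\rho,h\rangle=\int h\dd\rho$. To start a model from a compactly supported probability measure on $\R$, we \emph{project} it on the rescaled lattice. This means that each mass is shared between the two nearest admissible sites so as to preserve its mean.

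\begin{theorem}\label{thm:univ}
Let $\rho_*$ be a compactly supported probability measure with bounded density, and let $\varphi:\R\to\R$ be nondecreasing and Lipschitz. Start a model satisfying \eqref{eq:hyp} and the arcsine walk from $\rho_*$. Then the two corresponding values of
\[
\frac1M\log\E\big[e^{M\langle\rho_1,\varphi\rangle}\big]
\]
differ by a quantity that tends to $0$ as $M\to\infty$.
\end{theorem}

The proof uses no invariant measure, reversibility or duality for the general model.

\subsection*{Outline of the paper}
Section \ref{sec:exact} contains the two exact inputs on the arcsine walk: the asymptotics of its Laplace transform, and the gradient bound. Section \ref{sec:est} gives estimates valid for every model, in particular a second order expansion over a short time step. In Section \ref{sec:comp} we combine them to prove Theorems \ref{thm:univ} and \ref{thm:main}.

\section{Exact formulas for the arcsine walk}\label{sec:exact}

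For the arcsine walk, $\alpha=\frac12$.

\subsection{Fredholm determinant asymptotics}
Let $X_0=0$, let $|j|<t$ with $j+t$ odd, and put $n=(t+1-j)/2$ and $Z=\mathsf P(X_t>j)$. We use the moment formula of \cite[Sections 1.2 and 1.4]{BC}, as stated in the arXiv version of May 2021, with $\mu=\frac12$ and $\nu=1$. It says that $\E[Z^k]=m_k[f]$, where
\[
m_k[\phi]=\oint\!\cdots\!\oint\prod_{a<b}\frac{z_a-z_b}{z_a-z_b-1}\prod_{a=1}^k\phi(z_a)\frac{\mathrm dz_a}{2\pi i},\qquad
f(z)=\Big(\frac{1+z}z\Big)^n\Big(\frac{\frac12+z}{1+z}\Big)^t\frac1{1+z}.
\]
The contour of $z_k$ is a small circle around $0$. The contour of $z_a$ surrounds $0$ and the contour of $z_{a+1}$ shifted by $1$. No contour surrounds $-1$.

\begin{proposition}\label{prop:asym}
Let $\lambda\neq0$ and $j/\sqrt t\to b$, with $|b|<\min(1,1/(4|\lambda|))$. Then $\frac2{\sqrt t}\log\E[e^{\lambda\sqrt t Z/2}]$ converges to a limit $\Lambda_b(\lambda)$. This limit is continuous in $b$, and $\Lambda_0=\Lambda$.
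\end{proposition}

\begin{proof}
By reflection, $1-Z$ has the law of $\mathsf P(X_t>-j)$. Since $\Lambda(\lambda)=\lambda+\Lambda(-\lambda)$, it suffices to study $\E[e^{uZ}]$ for $u=-\lambda\sqrt t/2$ with $\lambda>0$.

\emph{First step: a determinant on a vertical line.} We use the large contour method, as in \cite[Section 3.2]{BoC}. Let $\phi$ be holomorphic near $\{\re z\geqslant-\frac12\}\setminus\{0\}$ and $O(|z|^{-2})$ at infinity. Deform each contour into a segment of $-\frac12+i\R$ closed by an arc on the right. Send the arcs to infinity, starting with that of $z_1$. No pole is crossed, and all variables end on the line $z=-\frac12+iy$, oriented downwards.

The identity $\sum_{\pi\in S_k}\prod_{a<b}\frac{z_{\pi a}-z_{\pi b}+1}{z_{\pi a}-z_{\pi b}}=k!$ and the Cauchy determinant show that the symmetrization of the double product is $\det[(1+z_a-z_b)^{-1}]$. On $L^2(\R,\mathrm dr)$, let $D=-i\partial_r$ and let $\mathsf e$ be multiplication by $e^{-r/2}\one_{r>0}$. Put $T[\phi]=\mathsf e\,\phi(-\frac12+iD)\,\mathsf e$. Its operator norm is at most $\sup|\phi|$, and its trace norm is at most $\int|\phi|\dd y/2\pi$. Since $(1+iy)^{-1}=\int_0^\infty e^{-r-iry}\dd r$, we get
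\[
\sum_{k\geqslant0}\frac{u^k}{k!}m_k[\phi]=\det(I-uT[\phi]).
\]

The function $f$ decays only like $1/z$, so we regularize. Let $f_0(z)=(z+\frac12+\sqrt t)^{-1}$ and $r_R(z)=(1+z/R)^{-1}$. The function $r_Rf_0$ has no pole inside the contours, so $\det(I-uT[r_Rf_0])=1$. Divide the formula for $\phi=r_Rf$ by this determinant and let $R\to\infty$. Then $m_k[r_Rf]\to m_k[f]$, $T[r_Rf_0]\to T[f_0]$ in norm, and $T[r_R(f-f_0)]\to T[f-f_0]$ in trace norm. Comparing Taylor coefficients,
\begin{equation}\label{eq:det}
\E[e^{uZ}]=\det\big(I-u(I-uT[f_0])^{-1}T[f-f_0]\big)
\end{equation}
for small $u$. Since $\re T[f_0]\geqslant0$, this extends analytically to all $u<0$.

\emph{Second step: asymptotics.} In the variable $\xi=y/\sqrt t$, the functions $\sqrt tf_0$ and $\sqrt tf$ become
\[
g^0(\xi)=\frac1{1+i\xi},\qquad g_t(\xi)=\frac1{i\xi}\Big(1+\frac1{4t\xi^2}\Big)^{-\frac{t+1}2}e^{ij\arctan\frac1{2\sqrt t\xi}}.
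\]
We now write $T[g]=\mathsf e\,g(D/\sqrt t)\,\mathsf e$. As $t\to\infty$, $g_t$ converges pointwise to
\[
g_\infty(\xi)=(i\xi)^{-1}e^{-1/(8\xi^2)+ib/(2\xi)}.
\]
The middle factor of $g_t$ is at most $(1+1/(8\xi^2))^{-1}$ for $t\geqslant2$. Hence, uniformly in $t$,
\[
|g_t|\leqslant\frac C{1+|\xi|},\qquad|g_t-g^0|\leqslant\frac C{1+\xi^2},\qquad|\re g_t|\leqslant\frac{4|j|}{\sqrt t}.
\]
For $s\in[0,1]$, let $A_s=I+\frac\lambda2T[g^0+s(g_t-g^0)]$. These operators are uniformly bounded, and $\re A_s\geqslant\frac12$ for large $t$. Differentiating in $s$, we deduce from \eqref{eq:det} that
\begin{equation}\label{eq:trace}
\log\E[e^{uZ}]=\frac\lambda2\re\int_0^1\Tr\big(A_s^{-1}T[g_t-g^0]\big)\dd s .
\end{equation}
For a small fixed $\varrho>0$, the norm of $I-\varrho A_s$ is bounded by a constant less than $1$. Thus $A_s^{-1}=\varrho\sum_{m\geqslant0}(I-\varrho A_s)^m$, uniformly in $s$ and $t$. The trace norm of $T[g_t-g^0]$ is $O(\sqrt t)$, so we may treat this series term by term.

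For this we use the classical Kac--Szeg\H o argument. If $g\in L^2$, the squared Hilbert--Schmidt norm of $\mathsf e\,g(D/\sqrt t)$ is $\sqrt t\|g\|_2^2/2\pi$. That of the commutator $[\mathsf e,g(D/\sqrt t)]$ is
\[
\sqrt t\int|\check g(v)|^2\,\|\mathsf e-\mathsf e(\cdot+v/\sqrt t)\|_2^2\dd v=o(\sqrt t),
\]
where $\check g$ is the inverse Fourier transform of $g$. Let $g_1,\dots,g_m\in L^2\cap L^\infty$ and $g\in L^1\cap L^\infty$. Write $g$ as a product of two functions in $L^2\cap L^\infty$, and commute the factors one at a time. Each commutation changes the trace by $o(\sqrt t)$, by the Cauchy--Schwarz inequality. Therefore
\[
\frac1{\sqrt t}\Tr\big(T[g_1]\cdots T[g_m]T[g]\big)\longrightarrow\frac1{2\pi}\int_0^\infty e^{-(m+1)r}\dd r\int_\R g_1\cdots g_mg\dd\xi .
\]
The same bounds allow $t$-dependent symbols that are uniformly bounded and converge in $L^2$, respectively in $L^1$.

Sum the series in \eqref{eq:trace}, integrate in $s$, and use $\int_0^\infty\log(1+ae^{-r})\dd r=-\Li(-a)$. We obtain
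\[
\Lambda_b(-\lambda)=\frac1\pi\re\int_\R\Big(\Li(-\lambda g^0/2)-\Li(-\lambda g_\infty/2)\Big)\dd\xi,
\]
which is continuous in $b$ by dominated convergence.

The function $\Li(-\lambda g^0/2)+\lambda g^0/2$ is holomorphic and $O(|\xi|^{-2})$ in the lower half-plane, so its integral vanishes. Hence the first term contributes $-\lambda/2$. For $b=0$, the function $g_\infty$ is purely imaginary. The identity $\re\Li(ix)=\frac14\Li(-x^2)$ and the substitution $w=1/(2\xi)$ then give \eqref{eq:Lambda}.
\end{proof}

\subsection{The gradient bound}
Label the position at time $t$ by $n=(x-t)/2$. One step of the arcsine walk is then the random stochastic matrix
\[
(KU)_n=B_nU_n+(1-B_n)U_{n-1}.
\]
Let $K^{(\tau)}=K_1\cdots K_\tau$ be a product of independent copies. Write $\langle\eta,U\rangle=\sum_n\eta_nU_n$.

\begin{proposition}\label{prop:grad}
Suppose that $0\leqslant U_n-U_{n-1}\leqslant\gamma$ for all $n$, and put $U^\tau=K^{(\tau)}U$. Let $\eta\geqslant0$ be finitely supported, with total mass $m$. Then, for all $\tau$ and $y$,
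\[
0\leqslant\E\Big[(U^\tau_y-U^\tau_{y-1})e^{\langle\eta,U^\tau\rangle}\Big]\leqslant\gamma e^{\gamma m}\,\E\Big[e^{\langle\eta,U^\tau\rangle}\Big].
\]
\end{proposition}

The proof uses an observable in which the lattice is shifted on one side of a marked site $y$:
\[
f_y(\eta,U)=\exp\Big(\sum_{n<y}\eta_nU_n+\sum_{n>y}\eta_nU_{n-1}\Big)\int_{U_{y-1}}^{U_y}e^{\eta_yu}\dd u .
\]
The next lemma says that the mark moves like one more walker.

\begin{lemma}\label{lem:mark}
For nondecreasing $U$, we have
\[
\E\big[f_y(\eta,KU)\big]=\E\big[B_yf_y(\eta K,U)+(1-B_y)f_{y-1}(\eta K,U)\big].
\]
\end{lemma}

\begin{proof}
Let $B,B'$ be independent arcsine variables. We claim that, for bounded measurable $F$,
\begin{equation}\label{eq:arcsine}
\E\int_0^1B\,F\big(Bu,\,u+B'(1-u)\big)\dd u=\E\int_0^BF(s,B)\dd s .
\end{equation}
Indeed, the left side integrates $F(s,t)$, over $0<s<t<1$, against the density
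\[
\int_s^t\frac{\sqrt s}{\pi u\sqrt{u-s}}\cdot\frac{\mathrm du}{\pi\sqrt{(t-u)(1-t)}}=\frac{\sqrt s}{\pi^2\sqrt{1-t}}\cdot\frac\pi{\sqrt{st}}=\frac1{\pi\sqrt{t(1-t)}} .
\]

Put $U'=KU$. The variables $U'_n\in[U_{n-1},U_n]$ are independent. Split the integral over $[U'_{y-1},U'_y]$ in $f_y(\eta,U')$ at the point $U_{y-1}$. The upper part has expectation
\begin{equation}\label{eq:upperpart}
\prod_{n<y}\E\big[e^{\eta_nU'_n}\big]\prod_{n>y+1}\E\big[e^{\eta_nU'_{n-1}}\big]\cdot\E\int_{U_{y-1}}^{U'_y}e^{\eta_yu+\eta_{y+1}U'_y}\dd u .
\end{equation}
On the other hand, $f_y(\eta K,U)=\int_{U_{y-1}}^{U_y}e^{\langle\eta,KW\rangle}\dd u$, where $W_n$ equals $U_n$, $u$ or $U_{n-1}$ according as $n<y$, $n=y$ or $n>y$. In $\E[B_yf_y(\eta K,U)]$, the sites $n\notin\{y,y+1\}$ give the two products in \eqref{eq:upperpart}. The two remaining sites give
\[
\E\int_{U_{y-1}}^{U_y}B_y\exp\Big(\eta_y\big(B_yu+(1-B_y)U_{y-1}\big)+\eta_{y+1}\big(B_{y+1}U_y+(1-B_{y+1})u\big)\Big)\dd u .
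\]
By \eqref{eq:arcsine}, transported to $[U_{y-1},U_y]$, this is the last factor of \eqref{eq:upperpart}.

In the same way, the lower part has expectation $\E[(1-B_y)f_{y-1}(\eta K,U)]$. Here the two special sites are $y-1$ and $y$, and \eqref{eq:arcsine} is applied to the reflected interval $[U_{y-2},U_{y-1}]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:grad}]
The matrix $K$ preserves monotonicity, which gives the first inequality. Iterating Lemma \ref{lem:mark},
\[
\E f_y(\eta,U^\tau)=\E\sum_zK^{(\tau)}(y,z)f_z(\eta K^{(\tau)},U)\leqslant\gamma\,\E e^{\langle\eta,U^\tau\rangle},
\]
because $f_z(\eta',U)\leqslant\gamma e^{\langle\eta',U\rangle}$ for all $\eta'\geqslant0$. Apply this to $\eta^+_n=\eta_{n-1}$. We have $f_y(\eta^+,U^\tau)\geqslant(U^\tau_y-U^\tau_{y-1})e^{\langle\eta,U^\tau\rangle}$. By translation invariance, $\E e^{\langle\eta^+,U^\tau\rangle}$ is obtained from $\E e^{\langle\eta,U^\tau\rangle}$ by replacing $U_n$ with $U_{n+1}\leqslant U_n+\gamma$. This costs at most a factor $e^{\gamma m}$.
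\end{proof}

\begin{remark}
The macroscopic equations of \cite{BSM1} form a derivative nonlinear Schr\"odinger system. A known gauge transformation \cite{WS} brings such a system to the Chen--Lee--Liu form, which obeys a maximum principle. The observable $f_y$ was suggested by this transformation. Our proofs do not use the macroscopic equations.
\end{remark}

\section{Estimates for a general model}\label{sec:est}

Constants $c,C>0$ depend only on the law of $B$, unless stated otherwise. Initial laws are finitely supported.

The two kinds of model have a common description. Let $H(t,x)=\mathsf P(X_t>x)$. An \emph{update at $x$} replaces $H(x)$ by
\[
BH(x-1)+(1-B)H(x+1).
\]
In the KMP chain each $x\in\Z$ is updated at rate $1$, and we set $\mathsf d=1$. In the discrete RWRE all $x\equiv t\pmod2$ are updated between times $t$ and $t+1$, and we set $\mathsf d=2$. In that case $\sum_x$ runs over the relevant sublattice and $\int\dd t$ denotes a sum.

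Let $P_t$ be the semigroup of the averaged walk, which is a simple random walk. Let $\Delta$ be the discrete Laplacian, and put
\[
m_x=H(x-1)-H(x+1),\qquad\bar H=\E H,\qquad\bar m=\E m,\qquad Y=H-\bar H .
\]
The noise created by an update is $\zeta_x=(B-\frac12)m_x+\frac12\Delta H(x)$ in the chain, and $\zeta_x=(B-\frac12)m_x$ in the discrete RWRE. In both cases $|\zeta_x|\leqslant m_x$.

\subsection{Displacement of the mass}
For an initial law $p$, let $D_r=\sum_zp_z\,\mathsf E\big[(|X_t-z|-r)_+\,\big|\,X_0=z\big]$.

\begin{lemma}\label{lem:disp}
For $l\geqslant1$, $t\leqslant l^2$, $r\geqslant0$ and integers $k\geqslant1$,
\[
\E[D_r^k]\leqslant e^{Cl}\Big(\frac{Ck}{\log(1+k/l)}\Big)^k(1+k/l)^{-cr}.
\]
Consequently, $\E[e^{KD_0}]\leqslant e^{C_Kl}$ for every $K>0$.
\end{lemma}

\begin{proof}
The second assertion follows by summing the exponential series, using $k^k/k!\leqslant e^k$. For the first, by Minkowski's inequality and the symmetry $B\leftrightarrow1-B$ of \eqref{eq:hyp}, it suffices to take $X_0=0$ and prove
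\begin{equation}\label{eq:Hk}
\E[H(t,x)^k]\leqslant e^{Cl}(1+k/l)^{-cx},\qquad x\geqslant0 .
\end{equation}
One then integrates the $L^k$ norms over $x\geqslant r$.

We use a Lyapunov function modelled on the bound states of the Bethe ansatz. Run $k$ walkers from $0$, independently given the environment. Let $s_x-l$ be the number of walkers in $(-\infty,x]$. For a small $c\leqslant\min(c_0,1)$, let
\[
\Psi=\exp\Big(-\frac c{\mathsf d}\int_\R\log\frac{s_x}{l+k\one_{x\geqslant0}}\dd x\Big).
\]
Initially $\Psi=1$. If all walkers are to the right of $x\geqslant0$, then $\Psi\geqslant(1+k/l)^{cx/\mathsf d}$. So \eqref{eq:Hk} follows once we show that $\E\Psi_t\leqslant e^{Ct/l}$, the expectation now including the walkers.

Put $B'=1-B$. An update at $x$ replaces $s_x$ by $s'=s_{x-1}+\mathrm{Bin}(s_{x+1}-s_{x-1},B')$. Given $B$, this has mean $\mu=(1-B')s_{x-1}+B's_{x+1}$ and variance at most $\mu-s_{x-1}$. From
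\[
\frac1{s'}=\frac1\mu-\frac{s'-\mu}{\mu^2}+\frac{(s'-\mu)^2}{\mu^2s'}
\]
and Jensen's inequality, we get
\begin{equation}\label{eq:bin}
\E[(s')^{-c}]\leqslant s_{x-1}^{-c}\,e^{-c\Upsilon(v_x)}\Big(1+\frac1{s_{x-1}}-\frac1{s_{x+1}}\Big).
\end{equation}
Here $v_x=\log(s_{x+1}/s_{x-1})$ and $\Upsilon(v)=-\frac1c\log\E[(B'e^v+1-B')^{-c}]$. The corrections $1/s_{x-1}-1/s_{x+1}$ sum to at most $2/l$.

By \eqref{eq:hyp}, $\Upsilon(v)\geqslant v-C_0$, with $C_0$ independent of $c$. Set $A=2C_0+2$. For $v\leqslant2A$, we have $\log(B'e^v+1-B')\geqslant B'v+\frac12e^{-2A}B'(1-B')v^2$. Hoeffding's lemma then gives $\Upsilon(v)\geqslant v/2+c_1v^2$ on $[0,2A]$, with $c_1\in(0,1]$ independent of $c$, provided $c$ is small. In particular $\Upsilon(v)\geqslant v/2$ for all $v\geqslant0$. In discrete time, multiplying \eqref{eq:bin} over $x$ therefore gives $\E[\Psi_{t+1}\mid\text{past}]\leqslant e^{2/l}\Psi_t$.

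In the chain, put $u_x=\log(s_x/s_{x-1})$, so that $v_x=u_x+u_{x+1}$. By \eqref{eq:bin}, the drift of $\Psi$, divided by $\Psi$, is at most $\sum_x(e^{c(u_x-\Upsilon(v_x))}-1)+C/l$. We have
\[
u_x-\Upsilon(v_x)\leqslant y_x:=\tfrac12(u_x\wedge A)-\tfrac12(u_{x+1}\wedge A)-c_1(v_x\wedge1)^2 .
\]
If $u_x,u_{x+1}\leqslant A$, this follows from the quadratic bound on $\Upsilon$. Otherwise it follows from $u_x-\Upsilon(v_x)\leqslant C_0-u_{x+1}$. Since $|y_x|\leqslant C(v_x\wedge1)$, we have $e^{cy_x}-1\leqslant cy_x+Cc^2(v_x\wedge1)^2$. The first two terms of $y_x$ telescope, so the sum over $x$ is nonpositive for small $c$.
\end{proof}

We record two consequences in the rescaled variables. Let $W_1$ be the Wasserstein distance. For the model started from $\rho$, set
\[
G_\delta(\rho,h)=\frac1M\log\E\big[e^{M\langle\rho_\delta,h\rangle}\big].
\]
First, $W_1(\rho_\delta,\rho)\leqslant D_0/N$. Hence, for $K$-Lipschitz $h$, $\delta\leqslant\ell^2$ and $\ell N\geqslant1$,
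\begin{equation}\label{eq:crude}
\E\big[e^{KMW_1(\rho_\delta,\rho)}\big]\leqslant e^{C_K\ell M},\qquad|G_\delta(\rho,h)-\langle\rho,h\rangle|\leqslant C_K\ell .
\end{equation}
Second, we have exponential tightness. For every $W_1$-precompact set $\cK$ and every $R$, there is a precompact set $\cK'$ such that, for large $M$,
\begin{equation}\label{eq:tight}
\PP(\rho_\delta\notin\cK')\leqslant e^{-RM}\qquad(\rho\in\cK,\ \delta\leqslant1).
\end{equation}
Indeed, $\int(|x|-2r)_+\dd\rho_\delta\leqslant\int(|x|-r)_+\dd\rho+D_{rN}/N$. By Lemma \ref{lem:disp} with $k=\lceil N\rceil$, we can choose $r_i$ such that $\PP(D_{r_iN}>N/i)\leqslant e^{-(R+i)M}$ and $\int(|x|-r_i)_+\dd\rho\leqslant1/i$ on $\cK$. Take for $\cK'$ the measures $\rho'$ with $\int(|x|-2r_i)_+\dd\rho'\leqslant2/i$ for all $i\geqslant1$.

\subsection{An energy identity}
On a time interval $[0,L]$, and for a deterministic weight $W(t,x)$, define
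\[
S(W)=\int_0^L\sum_xWm_x^2\dd t,\qquad\cE(W)=\frac14\int_0^L\sum_xW\bar m_x^2\dd t,\qquad S=S(1),\quad\cE=\cE(1).
\]
In discrete time, we reveal the variables $B$ of each time step one at a time. A martingale has \emph{size $a$} if it is a compensated sum of jumps, and an update at $x$ causes a jump of modulus at most $am_x$. For such a martingale and $\beta\in(0,1]$, the processes $\exp(\pm\beta\cM_t/a-2\beta^2S_t)$ are supermartingales. Here $S_t$ is the part of $S$ accumulated by time $t$. Hence
\begin{equation}\label{eq:mart}
\sup_{t\leqslant L}|\cM_t|\leqslant a(2\beta S+Z/\beta),\qquad\text{where }Z\geqslant0\text{ and }\PP(Z>y)\leqslant2e^{-y}.
\end{equation}

Write $\partial W=\partial_tW+\frac12\Delta W$ in the chain, and $\partial W=P_1W(t+1)-W(t)$ in discrete time. We claim that
\begin{multline}\label{eq:energy}
\sum_xWY^2\Big|_{t=L}=\int_0^L\sum_x(\partial W)Y^2\dd t-2\alpha\sigma^2S(W)+\cE(W)\\
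+\frac12\int_0^L\sum_xW\bar m(m-\bar m)\dd t+\cM+O\big(\|W\|_\infty(1+\sqrt S)\big).
\end{multline}
The martingale $\cM$ has size $C\|W\|_\infty\max(|Y|,m)$. In discrete time, the weight attached to $m(t)$ is $W(t+1)$.

In discrete time, the conditional mean of $Y(t+1,x)^2$ is $P_1(Y^2)-\frac14(m-\bar m)^2+\sigma^2m^2$. In the chain, the drift of $Y^2$ is
\[
Y\Delta Y+\E\zeta^2=\tfrac12\Delta(Y^2)-\tfrac14(m-\bar m)^2+\sigma^2m^2+\tfrac14\big((\Delta H)^2-(\Delta Y)^2\big).
\]
The last bracket equals $2\Delta H\Delta\bar H-(\Delta\bar H)^2$. It gives the error term in \eqref{eq:energy}, because $|\Delta H|\leqslant m$ and $\sum_x(\Delta\bar H)^2\leqslant C(1+t)^{-3/2}$. Finally,
\[
\sigma^2m^2-\tfrac14(m-\bar m)^2=-2\alpha\sigma^2m^2+\tfrac14\bar m^2+\tfrac12\bar m(m-\bar m).
\]
This proves \eqref{eq:energy}.

Take $W=1$. The left side is nonnegative, and $\frac12m\bar m\leqslant\alpha\sigma^2m^2+C\bar m^2$. With $\beta$ small in \eqref{eq:mart}, we get
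\begin{equation}\label{eq:S}
S\leqslant C(\cE+Z+1).
\end{equation}
Since $\sum_x\bar m_x^2\leqslant C(1+t)^{-1/2}$, it follows that
\begin{equation}\label{eq:expS}
\E[e^{cS}]\leqslant e^{CM}\qquad\text{for }L=N^2 .
\end{equation}

\subsection{One short time step}
Let $\Phi_u$ be the centred Gaussian density of variance $u$. For $\ell\in(0,1]$ and $\delta=\ell^2$, define
\begin{gather*}
Q_\ell(\rho)=\ell\,\|\rho*\Phi_\delta\|_2^2,\\
G^*_\delta(\rho,h)=\langle\rho,\Phi_\delta*h\rangle+\frac12\int_0^\delta\!\!\int_\R(\rho*\Phi_u)^2(\Phi_{\delta-u}*h')^2\dd x\dd u .
\end{gather*}
The quantity $Q_\ell$ detects condensation at scale $\ell$. If $\mathfrak m$ is the largest mass of an interval of length $\ell$, then
\begin{equation}\label{eq:Qmass}
c\,\mathfrak m^2\leqslant Q_\ell(\rho)\leqslant C\mathfrak m .
\end{equation}
Moreover $\|\rho*\Phi_u\|_2^2$ decreases in $u$, while $\sqrt u\,\|\rho*\Phi_u\|_2^2$ increases. Therefore $\int_0^\delta\|\rho*\Phi_u\|_2^2\dd u$ lies between $\ell Q_\ell$ and $2\ell Q_\ell$. The times $u$ within $\kappa\delta$ of $0$ or $\delta$ contribute at most a fraction $C\sqrt\kappa$ of this integral.

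Let $H_\rho(x)=\rho((x,\infty))$. For $a,\eta>0$, let $\mathcal B(a,\eta)$ be the event that, for all $x\in\R$,
\[
e^{aH_{\rho_\delta}(x+\eta)}\leqslant\big(\Phi_\delta*e^{aH_\rho}\big)(x)+\eta,\qquad
e^{-aH_{\rho_\delta}(x-\eta)}\leqslant\big(\Phi_\delta*e^{-aH_\rho}\big)(x)+\eta .
\]

\begin{proposition}\label{prop:step}
For every $K$ there are $a,R>0$, and for every $K,\epsilon>0$ there is $\theta>0$, with the following property. Fix $\ell\in(0,1]$, $\delta=\ell^2$ and $\eta>0$. As $M\to\infty$, uniformly over $K$-Lipschitz $h$ and initial laws $\rho$ with $Q_\ell(\rho)\leqslant\theta$,
\begin{equation}\label{eq:step}
|G_\delta(\rho,h)-G^*_\delta(\rho,h)|\leqslant\epsilon\ell Q_\ell(\rho)+o(1).
\end{equation}
Moreover, for any event $\mathcal A$ with $\PP(\mathcal A^c)\leqslant e^{-RM}$,
\begin{equation}\label{eq:steplow}
\frac1M\log\E\big[e^{M\langle\rho_\delta,h\rangle};\,\mathcal A\cap\mathcal B(a,\eta)\big]\geqslant G^*_\delta(\rho,h)-\epsilon\ell Q_\ell(\rho)-o(1).
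\end{equation}
\end{proposition}

\begin{proof}
Constants may now depend on $K$. We work in lattice units, with $l=\ell N$ and $L=l^2$. In discrete time, $L$ may be changed by $O(1)$.

Summation by parts gives
\[
\mathcal X:=M\big(\langle\rho_\delta,h\rangle-\E\langle\rho_\delta,h\rangle\big)=\sum_xk(L,x)Y(L,x).
\]
Here $k(L,x)$ is $\alpha\mathsf d$ times the average of $h'(\cdot/N)$ over a lattice cell. Put $k(t)=P_{L-t}k(L)$. Then $\mathcal X$ is the compensated sum of the jumps $k(t,x)\zeta_x$.

For $|\nu|\leqslant2$, let $\Gamma_\nu\geqslant0$ be the exponential compensator of $\nu\mathcal X$. It is $\int\sum_x\E_B[e^{\nu k\zeta}-1-\nu k\zeta]\dd t$ in the chain and $\sum_{t,x}\log\E_Be^{\nu k\zeta}$ in discrete time, where $\E_B$ averages over the current $B$. It is bounded for fixed $M$, and $\E e^{\nu\mathcal X-\Gamma_\nu}=1$.

Set $\Gamma^*=\cE(k^2)/(2\alpha\mathsf d)$. By the local central limit theorem, uniformly in $\rho$ and $h$,
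\[
MG^*_\delta(\rho,h)=M\E\langle\rho_\delta,h\rangle+\Gamma^*+o(N),\qquad\cE\leqslant CN\ell Q_\ell(\rho)+o(N).
\]
So we must compare $\log\E e^{\mathcal X}$ with $\Gamma^*$, up to a small multiple of $\cE$.

\emph{First step: a good event.} Put $\theta'=\theta^{1/8}$. Let $\vartheta$ be the first time at which $\|H(t)-H(0)\|_\infty>\theta'$, and let $\cG=\{\vartheta>L\}$. By \eqref{eq:Qmass}, every interval of length $l$ has initial mass at most $C\sqrt\theta$. Hence $|Y|$ and $m$ are at most $3\theta'$ before time $\vartheta$, if $\theta$ is small.

By monotonicity of $H$, we have $\|H(\vartheta)-H(0)\|_{L^1}\geqslant c\theta'^2l/\sqrt\theta=c\theta^{-1/4}l$. Given the past at time $\vartheta\leqslant L$, the mean of $H(L)$ is within $Cl$ of $H(\vartheta)$ in $L^1$. Jensen's inequality and Lemma \ref{lem:disp} give
\begin{equation}\label{eq:bad}
\PP(\cG^c)\leqslant e^{(C-c\theta^{-1/4})l},\qquad\E e^{2\mathcal X}\leqslant e^{Cl}.
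\end{equation}
For small $\theta$, it follows that $\E[e^{\mathcal X};\cG^c]\to0$.

\emph{Second step: the compensator.} Fix a small $\kappa>0$. Let $\chi(t)\in[0,1]$ be a smooth cutoff that vanishes outside $[\kappa L,(1-\kappa)L]$, equals $1$ on $[2\kappa L,(1-2\kappa)L]$, and satisfies $|\chi'|\leqslant C/(\kappa L)$. The weights $W=\chi k^2$ and $W=1-\chi$ satisfy $|\partial W|\leqslant C_\kappa/L$ and $|\nabla W|\leqslant C_\kappa/l$, by the heat kernel bounds.

A bounded number of martingales appear below. Once stopped at $\vartheta$, each has size at most $C_\kappa\theta'$. Let $Z$ be the maximum of their variables in \eqref{eq:mart} and of the one in \eqref{eq:S}, so that $\PP(Z>y)\leqslant Ce^{-y}$.

Call a quantity \emph{negligible} if, for any $\epsilon'>0$, its modulus is at most $\epsilon'(\cE+Z)+o(N)$ on $\cG$ once $\theta$ is small enough in terms of $\kappa$ and $\epsilon'$. By \eqref{eq:mart} and \eqref{eq:S}, these martingales are negligible, and so are $\theta'S$, $\sqrt S$ and $S/l$.

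\smallskip
(a) \emph{The quantity $L^{-1}\int_0^L\sum_xY^2\dd t$ is negligible.} Let $\psi$ be the uniform probability on a lattice interval of length $\kappa'l$. Then
\[
\sum_xY^2\leqslant2\sum_x(\psi*Y)^2+C(\kappa'l)^2\sum_x(m^2+\bar m^2).
\]
The second term contributes at most $C\kappa'^2(S+\cE)$, and $\kappa'$ can be taken as small as we like. The heat flow decreases $\sum_x(\psi*Y)^2$. The noise adds to it a drift of total at most $CS/(\kappa'l)$, and a martingale of size $C\theta'$. This proves (a).

\smallskip
(b) \emph{For $W=\chi k^2$, the quantity $\int\sum_xW\bar m(m-\bar m)\dd t$ is negligible.} After summation by parts it equals $\int\sum_xfY\dd t$, where $f$ is a discrete gradient of $W\bar m$. For $t\geqslant\kappa L$ we have $\bar m\leqslant C_\kappa\theta'/l$ and $|\nabla\bar m|\leqslant C_\kappa\theta'/L$, so $|f|\leqslant C_\kappa\theta'/L$. By Duhamel's formula, $\int\sum_xfY\dd t$ is the final value of a martingale of size $C_\kappa\theta'$.

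\smallskip
(c) \emph{In the chain, for $W=\chi k^2$, the quantity $\frac14\int\sum_xW(\Delta H)^2\dd t-\sigma^2S(W)$ is negligible.} An update at $x$ changes $p_x^2+p_{x+1}^2$ by $2\sigma^2m_x^2-\frac12(\Delta H(x))^2$ on average. Apply Dynkin's formula to $\sum_xWp_x^2$, which vanishes at times $0$ and $L$. The variations of $W$ contribute $O(C_\kappa S/l)$, and the martingale has size $C\theta'$.

\smallskip
By \eqref{eq:energy}, (a) and (b), the difference $2\alpha\sigma^2S(\chi k^2)-\cE(\chi k^2)$ is negligible. Next use \eqref{eq:energy} with $W=1-\chi$, as in the proof of \eqref{eq:S}. It shows that $S(1-\chi)$ is at most $C\cE(1-\chi)$ plus a negligible term. Also $\cE(1-\chi)\leqslant C\sqrt\kappa\,\cE+o(N)$.

On $\cG$,
\[
\Gamma_\nu=\frac{\nu^2}2\int_0^L\sum_xk^2\,\E_B\zeta^2\dd t+O(\theta'S).
\]
Here $\E_B\zeta^2=\sigma^2m^2$ in discrete time. In the chain $\E_B\zeta^2=\sigma^2m^2+\frac14(\Delta H)^2$, which (c) allows us to replace by $2\sigma^2m^2$ under the weight $\chi k^2$. Choose $\kappa$ first and $\theta$ afterwards. We conclude that, for any $\epsilon'>0$ and small enough $\theta$,
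\begin{equation}\label{eq:comp}
|\Gamma_\nu-\nu^2\Gamma^*|\leqslant\epsilon'(\cE+Z)+o(N)\qquad\text{on }\cG,\text{ for }|\nu|\leqslant2 .
\end{equation}

\emph{Third step: upper bound.} Take $\epsilon'\leqslant\frac14$ and $\nu=1+\sqrt{\epsilon'}$. By H\"older's inequality and \eqref{eq:comp},
\[
\E[e^{\mathcal X};\cG]\leqslant\E\big[e^{\Gamma_\nu/(\nu-1)};\cG\big]^{1-1/\nu}\leqslant\exp\big(\nu\Gamma^*+\epsilon'\cE+o(N)\big).
\]
Since $0\leqslant\Gamma^*\leqslant C\cE$, this and the first step prove the upper bound in \eqref{eq:step}. Applied to $2h$, they also give $\E e^{2\mathcal X}\leqslant e^{C\cE+o(N)}$.

\emph{Fourth step: lower bound.} Let $\widehat\PP$ have density $e^{\mathcal X-\Gamma_1}\leqslant e^{\mathcal X}$. For any event $\mathcal F$,
\[
\widehat\PP(\mathcal F)^2\leqslant\E[e^{2\mathcal X}]\,\PP(\mathcal F).
\]
Thus $\cG$ and $\mathcal A$ have $\widehat\PP$-probability tending to $1$, by \eqref{eq:bad}, if $R$ is large. So does the event $\{Z\leqslant C\cE+o(N)\}$, for suitable choices of the constant and of the $o(N)$ term. On the intersection of these events, \eqref{eq:comp} gives $\Gamma_1\geqslant\Gamma^*-C\epsilon'\cE-o(N)$.

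Since $\E[e^{\mathcal X};\mathcal F]=\widehat\E[e^{\Gamma_1};\mathcal F]$, it remains to show that $\widehat\PP(\mathcal B(a,\eta))\to1$. This will prove \eqref{eq:steplow}, and with it the lower bound in \eqref{eq:step}.

Under $\widehat\PP$, an update is reweighted by $e^{k\zeta}$, with normalization in discrete time. Let $f(H)=e^{\pm aH}$, and suppose that $am_x\leqslant1$. Write $f_*$ for the maximum of $f$ between $H(x+1)$ and $H(x-1)$. By convexity, the updated value $H'$ satisfies
\[
\E_Bf(H')\leqslant\tfrac12\big(f(H(x-1))+f(H(x+1))\big)-ca^2m_x^2f_* .
\]
The reweighting changes the drift of $f(H(x))$ by at most $Cam_x^2f_*$. Fix $a=a(K)$ so large that $ca^2\geqslant Ca$, and take $\theta$ so small that $3a\theta'\leqslant1$. Then, before $\vartheta$, $f(H)$ is a subsolution of the averaged heat equation, up to $\widehat\PP$-martingales with jumps $O(m_x)$.

Partition the line into intervals $I$ of length $\eta N/2$. By Duhamel's formula, on $\cG$ the average of $f(H(L))$ over $I$ is at most the average of $P_Lf(H(0))$ plus a martingale $\cM_I$. The coefficients of the noise at a given point in the various $\cM_I$ sum to at most $C/(\eta N)$.

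Stop these martingales at $\vartheta$, or when $S_t$ exceeds $N^{3/2}$. By \eqref{eq:S}, the $\widehat\PP$-probability that they are stopped before time $L$ tends to $0$. After stopping,
\[
\sum_I\widehat\E[\cM_I^2]\leqslant\frac{CN^{3/2}}{(\eta N)^2}\longrightarrow0 .
\]
So $\sup_I|\cM_I|\to0$ in $\widehat\PP$-probability. Both $f(H(L))$ and $P_Lf(H(0))$ are monotone in $x$, and every interval of length $\eta N$ contains one of the intervals $I$. The central limit theorem now gives $\widehat\PP(\mathcal B(a,\eta))\to1$.
\end{proof}

\section{Comparison with the arcsine walk}\label{sec:comp}

\subsection{The value function}
Fix a model, and fix $\rho_*$ and $\varphi$ as in Theorem \ref{thm:univ}. We may assume that $\varphi(0)=0$. Let $b$ be the Lipschitz constant of $\varphi$. Quantities that refer to the arcsine walk carry the superscript $\mathrm{arc}$. This walk uses the same $M$ as the given model, so its rescaled lattice has spacing $1/M$.

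Let $U_s(x)$ be the quenched mean of $\varphi$ at rescaled time $1$, for the arcsine walk started from $x$ at rescaled time $s$. Extend it to $\R$ by linear interpolation. For a compactly supported probability measure $\rho$, define
\[
F_s(\rho)=\frac1M\log\E\big[e^{M\langle\rho,U_s\rangle}\big].
\]
Interpolating $U_s$ amounts to projecting $\rho$. So Theorem \ref{thm:univ} compares $\frac1M\log\E e^{M\langle\rho_1,\varphi\rangle}$ with $F_0(\rho_*)$. We have $F_1(\rho)=\langle\rho,\varphi\rangle+O(1/M)$, and the Markov property gives
\begin{equation}\label{eq:dpp}
e^{MF_s(\rho)}=\E\big[e^{MF_{s+\delta}(\rho^{\rm arc}_\delta)}\big].
\end{equation}

By Jensen's inequality, $F_s(\rho')\geqslant F_s(\rho)+\langle\rho'-\rho,h_\rho\rangle$, where
\[
h_\rho=\frac{\E[U_se^{M\langle\rho,U_s\rangle}]}{\E[e^{M\langle\rho,U_s\rangle}]}.
\]
Apply Proposition \ref{prop:grad} with $m=M$ and $\gamma=b/M$. It shows that $h_\rho$ is $K$-Lipschitz, with
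\[
K=be^b,
\]
uniformly in $M$, $s$ and $\rho$. Absorbing constants into $h$, we can therefore write
\begin{equation}\label{eq:tangent}
F_s(\rho)=\max_{h\in\mathcal H_s}\langle\rho,h\rangle
\end{equation}
for a family $\mathcal H_s$ of $K$-Lipschitz functions. In particular, $F_s$ is $K$-Lipschitz for $W_1$. From now on, constants may depend on $K$ and $\rho_*$.

\begin{lemma}\label{lem:linear}
For any model, uniformly in $s,\delta\in[0,1]$ and in $\rho$ in a precompact set,
\[
\frac1M\log\E\big[e^{MF_s(\rho_\delta)}\big]=\sup_{h\in\mathcal H_s}G_\delta(\rho,h)+o(1).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:tangent}, the left side is at least the supremum. By \eqref{eq:crude}, the supremum is at least $F_s(\rho)-C$.

Take $\cK'$ as in \eqref{eq:tight}, with $R$ large. By the Cauchy--Schwarz inequality and \eqref{eq:crude}, the event $\{\rho_\delta\notin\cK'\}$ can be discarded. Choose a finite $\eta$-net of $\cK'$, and for each of its points a maximizer in \eqref{eq:tangent}. On $\cK'$, the function $F_s$ is within $2K\eta$ of the maximum of these linear functionals. Their number does not depend on $M$. Let $M\to\infty$ and then $\eta\to0$.
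\end{proof}

Fix $\epsilon>0$. Let $\theta$ be half the smaller of the two values that Proposition \ref{prop:step} gives for our model and for the arcsine walk. For fixed $\ell$, projection changes $Q_\ell$ and $G^*_\delta$ by $o(1)$. Since $G^*_\delta$ does not depend on the model, \eqref{eq:dpp}, Lemma \ref{lem:linear}, \eqref{eq:step} and \eqref{eq:crude} give, for $\delta=\ell^2$,
\begin{equation}\label{eq:onestep}
\frac1M\log\E\big[e^{MF_{s+\delta}(\rho_\delta)}\big]\leqslant F_s(\rho)+2\epsilon\ell Q_\ell(\rho)+C\ell\,\one_{Q_\ell(\rho)>\theta}+o(1).
\end{equation}
This holds uniformly on precompact sets. For a step of length $\delta\leqslant\ell^2$, the same bound holds with error $C\ell+o(1)$.

\subsection{Upper bound in Theorem \ref{thm:univ}}
The condensed steps in \eqref{eq:onestep} need not be rare at any given scale. We therefore average over many scales.

Fix $\ell$, put $\delta=\ell^2$, and choose an offset $o\in[0,\delta)$. Divide $[0,1]$ at the points $s_i=o+i\delta$. All steps have length $\delta$, except possibly the first and the last. Let
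\[
\mathcal R_{\ell,o}=M\sum_i\Big(2\epsilon\ell Q_\ell(\rho_{s_i})+C\ell\,\one_{Q_\ell(\rho_{s_i})>\theta}\Big).
\]
By \eqref{eq:tight} and \eqref{eq:crude}, we may discard the paths for which some $\rho_{s_i}$ leaves a suitable precompact set. Iterating \eqref{eq:onestep}, we obtain, uniformly in $o$,
\begin{equation}\label{eq:iter}
\E\big[e^{M\langle\rho_1,\varphi\rangle-\mathcal R_{\ell,o}}\big]\leqslant e^{M(F_0(\rho_*)+C\ell+o(1))}.
\end{equation}

Let $e_s=N\sum_xm_x(sN^2)^2$. Then $M\int_0^1e_s\dd s\leqslant C(S+1)$, where $S$ is computed over $[0,N^2]$. By Young's inequality, $Q_\ell(\rho_s)\leqslant C\ell e_s$ when $\ell N\geqslant1$. Hence the average of $\mathcal R_{\ell,o}$ over $o$ is at most
\[
CM\int_0^1\Big(\epsilon e_s+\ell^{-1}\one_{\ell^{-1}<Ce_s/\theta}\Big)\dd s .
\]
Now average also over the $n$ scales $\ell=2^{-j}$, $n<j\leqslant2n$. The sum over these scales of $\ell^{-1}\one_{\ell^{-1}<Ce_s/\theta}$ is at most $2Ce_s/\theta$. So the full average of $\mathcal R_{\ell,o}$ is at most $C(\epsilon+1/(n\theta))(S+1)$.

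Take $n$ such that $n\theta\epsilon\geqslant1$ and $2^{-n}\leqslant\epsilon$. Averaging \eqref{eq:iter} and using Jensen's inequality,
\[
\frac1M\log\E\big[e^{M\langle\rho_1,\varphi\rangle-C\epsilon S}\big]\leqslant F_0(\rho_*)+C\epsilon+o(1).
\]
The function $\mu\mapsto\frac1M\log\E[e^{M\langle\rho_1,\varphi\rangle+\mu S}]$ is convex. By \eqref{eq:crude} and \eqref{eq:expS}, it is bounded on a fixed neighbourhood of $0$, uniformly in $M$. It is therefore uniformly Lipschitz near $0$. Removing the term $C\epsilon S$ thus costs $O(\epsilon)$. Since $\epsilon$ is arbitrary,
\[
\limsup_{M\to\infty}\Big(\frac1M\log\E\big[e^{M\langle\rho_1,\varphi\rangle}\big]-F_0(\rho_*)\Big)\leqslant0 .
\]

\subsection{Lower bound in Theorem \ref{thm:univ}}
Here we follow paths along which no condensation occurs. We control their modulus of continuity by doubling the space variable, as is done for quasilinear parabolic equations \cite{AC}.

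Let $a$ and $R$ be given by Proposition \ref{prop:step}. Take $\delta=\ell^2=1/n$ and $\eta=\ell^3$. Set
\[
\omega_\rho(r)=\sup_xe^{a(H_\rho(x)-H_\rho(x+r))},
\]
which is at most $1$ for $r\leqslant0$. Let $\mathcal N$ be a standard Gaussian variable. On $\mathcal B(a,\eta)$, multiplying the two defining inequalities gives
\begin{equation}\label{eq:omega}
\omega_{\rho_\delta}(r)\leqslant\mathbf E\,\omega_\rho\big(r+2\eta+\sqrt2\,\ell\mathcal N\big)+C\eta,
\end{equation}
where $\mathbf E$ averages over $\mathcal N$. For $r>0$, the conditional mean of $r+\sqrt2\ell\mathcal N$, given that it is nonpositive, is at least $-2\ell$. Hence
\begin{equation}\label{eq:barrier}
\mathbf E\Big[\big(r+\sqrt2\ell\mathcal N+2\ell\big)\one_{r+\sqrt2\ell\mathcal N>0}\Big]\leqslant r+2\ell .
\end{equation}

Choose precompact sets $\cK_0,\dots,\cK_n$, where $\cK_0$ contains the projections of $\rho_*$ and each $\cK_{i+1}$ is obtained from $\cK_i$ by \eqref{eq:tight}. Let $\mathcal P_i$ be the set of $\rho\in\cK_i$ such that
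\[
\omega_\rho(r)\leqslant1+A(r+2\ell)+iA'\eta\qquad\text{for all }r>0 .
\]
Since $\rho_*$ has a bounded density, we can fix $A$, independent of $\ell$, so that $\rho_0\in\mathcal P_0$ for large $M$. By \eqref{eq:omega} and \eqref{eq:barrier}, we can fix $A'$, also independent of $\ell$, with the following property: if $\rho\in\mathcal P_i$, then $\rho_\delta\in\mathcal P_{i+1}$ on the event $\mathcal B(a,\eta)\cap\{\rho_\delta\in\cK_{i+1}\}$.

Since $n\eta=\ell$, a measure in $\mathcal P_i$ gives mass at most $C\ell$ to each interval of length $\ell$. By \eqref{eq:Qmass}, it satisfies $Q_\ell\leqslant C\ell$. We take $\ell$ so small that $C\ell\leqslant\theta$.

Let $\rho\in\mathcal P_i$. By \eqref{eq:dpp} and Lemma \ref{lem:linear}, there is $h\in\mathcal H_{(i+1)\delta}$ with $G^{\rm arc}_\delta(\rho,h)\geqslant F_{i\delta}(\rho)-o(1)$. We use \eqref{eq:tangent}, then \eqref{eq:steplow} for our model, and then \eqref{eq:step} for the arcsine walk. This gives
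\begin{align*}
\frac1M\log\E\big[e^{MF_{(i+1)\delta}(\rho_\delta)};\,\rho_\delta\in\mathcal P_{i+1}\big]
&\geqslant G^*_\delta(\rho,h)-C\epsilon\delta-o(1)\\
&\geqslant F_{i\delta}(\rho)-2C\epsilon\delta-o(1).
\end{align*}
After $n=1/\delta$ steps,
\[
\frac1M\log\E\big[e^{M\langle\rho_1,\varphi\rangle}\big]\geqslant F_0(\rho_*)-2C\epsilon-o(1).
\]
The constant does not depend on $\epsilon$, so Theorem \ref{thm:univ} is proved. \qed

\subsection{Proof of Theorem \ref{thm:main}}
Take $M=\alpha\sqrt t$, so that $N^2=t$. Let $\lambda>0$ and let $\epsilon>0$ be small. Updates preserve the pointwise order of the functions $H$. Therefore, in a fixed environment, $\mathsf E[\varphi(X_t/N)]$ is nondecreasing in the starting point whenever $\varphi$ is nondecreasing.

Let $\rho_*$ be uniform on $[-\epsilon,0]$. Let $\varphi$ vanish on $(-\infty,\epsilon]$, equal $\lambda$ on $[2\epsilon,\infty)$, and be linear in between. For our model, $\lambda J_t\geqslant\langle\rho_1,\varphi\rangle$. For the arcsine walk, $\langle\rho_1^{\rm arc},\varphi\rangle$ is at least $\lambda$ times the quenched probability of travelling from $-\epsilon-O(1/M)$ to the right of $2\epsilon$. By Theorem \ref{thm:univ} and Proposition \ref{prop:asym},
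\[
\liminf_{t\to\infty}\frac1M\log\E\big[e^{\lambda MJ_t}\big]\geqslant\Lambda_{3\epsilon}(\lambda).
\]
In the same way, with $\rho_*$ uniform on $[0,\epsilon]$ and $\varphi$ rising from $0$ to $\lambda$ on $[-2\epsilon,-\epsilon]$, the limit superior is at most $\Lambda_{-3\epsilon}(\lambda)$. Letting $\epsilon\to0$ proves the theorem for $\lambda>0$. The case $\lambda=0$ is trivial.

The argument is unchanged if $J_t$ is replaced by $\mathsf P(X_t\geqslant0)$. Now $1-J_t$ is this latter probability for the reflected model. That model has $1-B$ in place of $B$, and so satisfies \eqref{eq:hyp} with the same $\alpha$. For $\lambda<0$ the limit is therefore $\lambda+\Lambda(-\lambda)=\Lambda(\lambda)$. \qed

\end{document}
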